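\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}
\newcommand{\qed}{\hfill$\blacksquare$}

\title{Complete quantum-classical duality\\ for Gaudin magnets with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vasilyev, Zabrodin and Zotov showed that the Bethe eigenvalues of the
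$\mathfrak{gl}_2$ Gaudin magnet with boundary lie on the zero level of the
Calogero-Moser integrals of type B, C or D. We extend this to an exact
correspondence for magnets of any rank, including supersymmetric ones. For all
complex parameters we determine which points of the zero level belong to which
magnet. For real parameters we prove that the spectrum is simple in every
irreducible representation of the hyperoctahedral group, find all degeneracies
and count the points. When the boundary parameter is an integer, the answer is
given by cup diagrams. It follows that the Calogero-Moser cellular characters of
types B and D are Lusztig's constructible characters, as predicted by Bonnaf\'e
and Rouquier.
\end{abstract}

\section{Introduction: quantum-classical duality}

The quantum-classical duality computes the spectrum of a Gaudin magnet by a
classical recipe. One places $N$ Calogero-Moser particles at the marked points
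$z_i$ of the magnet, prescribes the values of the integrals of motion, and solves
for the velocities $p_i$. The solutions should be the joint eigenvalues of the
Gaudin Hamiltonians. For the root system of type A see \cite{MTV12,GZZ}.

For the root systems B, C and D the duality was found in \cite{VZZ}. The main
theorem of that paper states that the eigenvalues of the $\mathfrak{gl}_2$ magnet
with boundary given by the Bethe ansatz make the classical Lax matrix nilpotent.
In \cite{VZZ2} this was extended to $\mathfrak{gl}(1|1)$ and
$\mathfrak{gl}(0|2)$. These results go in one direction, and a single magnet of
this size does not account for the whole zero level. The problem of deciding to
which magnet a given classical solution belongs is raised in \cite{VZZ2}.

The case $N=2$ shows what a complete answer has to include. Let $\xi$ be the
boundary parameter and put $x_i=z_i^2$. The Lax matrix is nilpotent at the four
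points
\begin{equation}\label{ex1}
z_1p_1=a\xi+\frac{2bx_1}{x_1-x_2},\qquad
z_2p_2=a\xi-\frac{2bx_2}{x_1-x_2},\qquad a,b=\pm1,
\end{equation}
and at the two points
\begin{equation}\label{ex2}
z_1p_1=-z_2p_2=\pm\Big(\xi^2+\frac{4x_1x_2}{(x_1-x_2)^2}\Big)^{1/2}.
\end{equation}
They come from the four one-dimensional representations and the two-dimensional
representation of the Weyl group of type ${\rm B}_2$. The $\mathfrak{gl}_2$ magnet
misses the points (\ref{ex1}) with $b=-1$ when $\xi$ is generic. For $\xi=0,\pm1$
points coming from different representations coincide for all $z$, and only four
remain. So the structure of the spectrum changes at integer values of $\xi$. Both
the ${\rm D}_N$ model ($\xi=0$) and the ${\rm B}_N$ model of \cite{VZZ} ($\xi=2$)
have integer $\xi$.

Let us recall what else is known. A relativistic version of the duality, stated
for nondegenerate solutions of the Bethe equations, was recently given in
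\cite{KSS}. The theory of rational Cherednik algebras \cite{EG,BR} identifies the
spectrum of the Gaudin operators in the regular representation of a reflection
group with a fibre of the Calogero-Moser space. Theorem 1 below is this fact
written in terms of the Lax matrix, and we include a short direct proof. That
theory does not determine the eigenspaces. Their characters for generic $z$ are
called the \emph{Calogero-Moser cellular characters}, and the conjectures of
Bonnaf\'e and Rouquier \cite{BR} predict that they are the constructible characters
of Lusztig \cite{Lus}. In type B this was checked for generic parameters and for
$N=2$ in \cite{Lac}. The strongest general result we know is that of Jacon and
Lacabanne \cite{JL}: every constructible character of type B is a sum of cellular
characters.

{\bf Purpose of the paper} is to give the complete correspondence. Theorem 2
decides, for all complex $z$ and $\xi$, in which representations a given point of
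the zero level occurs. Theorem 3 gives all multiplicities and the number of points
for all real $z$ and $\xi$, with no genericity assumption. The equality of cellular
and constructible characters in types B and D is a corollary.

We follow Mukhin, Tarasov and Varchenko \cite{MTV09,MTVre} in attaching to an
eigenvalue a space of quasi-polynomials with prescribed Wronskian; see also
\cite{Uv}. For $\xi\notin\Z$ our argument is an adaptation of their type A theory.
It is combined with the principle that a map whose real fibres consist of real
points is unramified at smooth real points, cf.\ \cite{KS}. The main new step
concerns integer $\xi$. There the quasi-polynomials acquire logarithms, and their
monodromy defines a diagram of arcs. We show that self-adjointness of the
Hamiltonians forces this diagram to be planar, and that planarity implies
simplicity of the spectrum.

Sections 2 and 3 introduce the classical and the quantum models. The results are
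stated in Section 4 and proved in Section 5. Section 6 contains concluding remarks.
Two lemmas on cup diagrams are proved in the appendix.

\section{Calogero-Moser models for classical root systems}

We set the coupling constant $\hbar$ equal to $1$; it is restored by rescaling the
velocities. Put $x_i=z_i^2$. Throughout the paper $z=(z_1,\dots,z_N)\in\C^N$ is
\emph{admissible}, which means that the $x_i$ are nonzero and pairwise distinct.
Indices $a,b$ run over $\pm1,\dots,\pm N$, with $z_{-a}=-z_a$ and $p_{-a}=-p_a$.
The Lax matrix \cite{OP} is
\begin{equation}\label{lax}
L_{aa}=p_a,\qquad L_{ab}=\frac{c_{ab}}{z_a-z_b}\quad(a\ne b),\qquad
c_{ab}=\begin{cases}1,& b\neq\pm a,\\ 2\xi,& b=-a,\end{cases}
\end{equation}
and the Hamiltonian is
\[
\frac14\tr L^2=\frac12\sum_i p_i^2-\sum_{i<k}\Big(\frac1{(z_i-z_k)^2}
+\frac1{(z_i+z_k)^2}\Big)-\frac{\xi^2}{2}\sum_i\frac1{z_i^2}.
\]
This is the ${\rm C}_N$ model of \cite{VZZ}, and the ${\rm D}_N$ model if $\xi=0$.
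The matrix $S_{ab}=\delta_{a,-b}$ satisfies $SLS=-L$, so the traces of odd powers
of $L$ vanish. The \underline{zero level} is
\begin{equation}\label{zero}
\cZ=\cZ(z,\xi)=\{p\in\C^N:\ \tr L^{2j}=0,\ j=1,\dots,N\}
=\{p:\ L\ \hbox{is nilpotent}\}.
\end{equation}

The remaining Lax matrices of \cite{OP} have size $2N+1$. Such a matrix $\hat L$
is obtained from (\ref{lax}), with a parameter $\xi_0$ in place of $\xi$, by adding
the entries $\hat L_{a0}=-\hat L_{0a}=g/z_a$ and $\hat L_{00}=0$, where
$g^2=2-2\xi_0$. The ${\rm B}_N$ model is the case $\xi_0=0$.

\paragraph{Reduction to $N\times N$ matrices.}
Let $\one$ be a column of ones of the appropriate length and let $J=\one\one^T$.
Put $X={\rm diag}(x_i)$ and
\begin{equation}\label{theta}
\Theta_{ii}=\frac{z_ip_i}{2},\qquad \Theta_{ik}=\frac{x_i}{x_k-x_i}\quad(i\ne k),
\qquad Y=X^{-1}\Big(\Theta^2-\frac{\xi^2}{4}\Big).
\end{equation}
Comparing entries gives
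\begin{equation}\label{conj}
X^{-1}\Theta X=\Theta+J-1.
\end{equation}

\noindent{\bf Lemma 1.} {\em
{\rm(i)} $\tr L^j=\one^TL^j\one$ for $j\geq1$.
{\rm(ii)} If $Y^l\one=0$ for some $l$, then $L$ is nilpotent.
{\rm(iii)} $\det(t-\hat L)=t\det(t-L)$, where $L$ is taken with $\xi=2-\xi_0$.}

\noindent{\it Proof.} (i) We have $[{\rm diag}(z_a),L]=J-1+(2\xi-1)S$. Multiply by
$L^j$ and take the trace. The left side gives zero, and $\tr SL^j=0$ because
$SL=-LS$.

(ii) The matrix $L^T$ exchanges even vectors ($u_{-i}=u_i$) and odd vectors
($u_{-i}=-u_i$). Use the coordinates $u_i$ on even vectors and $z_iu_i$ on odd
ones. Then $L^T$ acts on even vectors as $2(\Theta-\xi/2)$ and on odd vectors as
$2X^{-1}(\Theta+\xi/2)$. So $(L^T)^2=4Y$ on even vectors. By (i), $\tr L^j=0$ for
all $j\ge2l$, and $L$ is nilpotent.

(iii) By (\ref{conj}), on odd vectors
\[
(L^T)^2=4\Theta X^{-1}\Theta+\xi(2-\xi)X^{-1}-2\xi JX^{-1}.
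\]
For $\hat L$ the extra coordinate is even. One has to replace $\xi$ by $\xi_0$ in
this expression and add $-2g^2JX^{-1}$. Since $\xi_0+g^2=2-\xi_0$, the result is
the same expression with $\xi=2-\xi_0$. The characteristic polynomials of $L$ and
$\hat L/t$-normalized by the extra even coordinate, that is, $\det(t-L)$ and
$t^{-1}\det(t-\hat L)$, are both the determinant of $t^2$ minus this operator.
\qed

By (iii) it is enough to study (\ref{lax}). The ${\rm B}_N$ model corresponds to
$\xi=2$.

\section{Gaudin model with boundary}

Let $W$ be the group of signed permutations. For $b\neq\pm a$ let $s_{ab}$ be the
reflection $a\leftrightarrow b$, $-a\leftrightarrow-b$, and let
$s_{a,-a}=\sigma_a$ be the sign change. The \underline{Gaudin Hamiltonians} are the
elements $\bH_a=\sum_{b\ne a}c_{ab}s_{ab}/(z_a-z_b)$ of $\C[W]$. Thus
$\bH_{-i}=-\bH_i$ and
\begin{equation}\label{gaudin}
\bH_i=\frac{\xi\sigma_i}{z_i}+\sum_{k\neq i}\Big(\frac{s_{ik}}{z_i-z_k}
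+\frac{\sigma_is_{ik}\sigma_i}{z_i+z_k}\Big),\qquad i=1,\dots,N.
\end{equation}
They commute \cite{Ch}.

A \underline{magnet} is specified by a superspace $V=V_+\oplus V_-$. Its space of
states is $V^{\otimes N}$. The element $s_{ik}$ acts as the graded permutation, and
$\sigma_i$ acts in the $i$-th factor as $\pm1$ on $V_\pm$. The Hamiltonians of the
$\mathfrak{gl}_2$ magnet of \cite{VZZ} are the case $V_+=V_-=\C$.

The irreducible representations $V_\la$ of $W$ are labelled by pairs of partitions
$\la=(\la^+,\la^-)$ with $|\la^+|+|\la^-|=N$. The sign changes act by $\pm1$ on the
part $\la^\pm$. Schur-Weyl duality \cite{BeRe} gives
\begin{equation}\label{sw}
V^{\otimes N}=\bigoplus_\la V_\la\otimes\mathbb S_{\la^+}(V_+)\otimes
\mathbb S_{\la^-}(V_-).
\end{equation}
If $V_\pm=\C^{r_\pm|s_\pm}$, the summand is nonzero exactly when
$\la^\pm_{r_\pm+1}\leq s_\pm$ for both signs.

Let $\mu_\la(p)$ be the dimension of the generalized joint eigenspace of the
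$\bH_i$ in $V_\la$ with eigenvalues $p_i$, so that
\begin{equation}\label{char}
\det\nolimits_{V_\la}\Big(s-\sum_it_i\bH_i\Big)=
\prod_p\Big(s-\sum_it_ip_i\Big)^{\mu_\la(p)}.
\end{equation}
Put $\Spec V_\la=\{p:\mu_\la(p)>0\}$. By (\ref{char}) the spectrum, counted with
multiplicities, depends continuously on $z$ and $\xi$. The generalized eigenspace
$E_p\subset\C[W]$ of left multiplication by the $\bH_i$ is a right $W$-module. It
contains $V_\la$ with multiplicity $\mu_\la(p)$. We need two standard facts.

\noindent\underline{The asymptotic zone.} As all ratios $z_i/z_{i+1}$ tend to zero,
\begin{equation}\label{jm}
\frac{z_i\bH_i}{2}\ \longrightarrow\ \frac{\xi\sigma_i}{2}
+\frac12\sum_{k<i}(s_{ik}+s_{i,-k}).
\end{equation}
These Jucys-Murphy elements are diagonal in the basis of $V_\la$ labelled by
standard tableaux \cite{Ram}. The $i$-th eigenvalue is the \emph{shifted content}
of the box containing $i$. For the box in row $r$ and column $r'$ of $\la^\pm$ it
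equals $\pm\xi/2+r'-r$. We write $\chi_\la(s)$ for the monic polynomial whose roots
are the shifted contents of $\la$.

\noindent\underline{Analytic branches.} For real $z$ and $\xi$ the $\bH_i$ are
Hermitian. Along a real analytic curve $(z(t),\xi(t))$ they have a joint eigenbasis
which is analytic in $t$. For one matrix this is Rellich's theorem
\cite[Ch.~II, \S6]{Kato}. For a commuting family, apply it to a real linear
combination that separates the joint eigenvalues at a value of $t$ where their
number is maximal. Its eigenvectors are joint eigenvectors near this value, and
hence for all $t$.

\section{Statement of duality}

\noindent{\bf Theorem 1.} {\em For all admissible $z$ and all $\xi\in\C$ the
identity $\det(t-L)|_{p=\bH}=t^{2N}$ holds in $\C[W]$. Conversely, every point of
$\cZ$ is a joint eigenvalue. Its multiplicity as a solution of (\ref{zero}) equals
$\dim E_p=\sum_\la\mu_\la(p)\dim V_\la$.}

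With Lemma 1(iii), this gives nilpotency of all three Lax matrices for all
eigenvalues of all magnets, without the Bethe ansatz. The ${\rm B}_N$ eigenvalues
of \cite{VZZ} arise here at $\xi=2$ from $\la=((N-M,M),\emptyset)$. On these
representations (\ref{gaudin}) is a periodic Gaudin model in the variables $x_i$.

\paragraph{Diagrams.}
The automorphism $\sigma_i\mapsto-\sigma_i$ changes the sign of $\xi$ and exchanges
$\la^+$ with $\la^-$. So among the integers it suffices to consider $\xi=d\geq0$.
For an integer $d\ge0$ put $m=N+d$ and
\begin{equation}\label{symbol}
A_\la=\{\la^+_i+m-i:\ 1\le i\le m\},\qquad
B_\la=\{\la^-_i+N-i:\ 1\le i\le N\}.
\end{equation}
Let $\Sigma_\la$ be the union of $A_\la$ and $B_\la$ as a multiset. Its elements are
\emph{doubles}, which lie in both sets, and \emph{singles}. There are
$k=k(\la)=|B_\la\setminus A_\la|$ singles in $B_\la$ and $k+d$ singles in $A_\la$.

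A \emph{diagram} $\pi$ consists of such a multiset $\Sigma$ and $k$ disjoint pairs
$(i,j)$ of singles with $i<j$, called \emph{arcs}. The other $d$ singles are called
\emph{rays}. It is a \emph{cup diagram} if it has no two arcs $(i,j)$, $(i',j')$
with $i<i'<j<j'$, and no ray $c$ with $i<c<j$ for an arc $(i,j)$.

We say that $\la$ \emph{orients} $\pi$ if $\Sigma_\la=\Sigma$ and every arc has one
end in $A_\la$ and the other in $B_\la$. The rays then lie in $A_\la$. Every diagram
has exactly $2^k$ orientations. Put
\begin{equation}\label{P}
P_\pi=\bigoplus_{\la\ {\rm orients}\ \pi}V_\la .
\end{equation}
In Section 5 we attach to each $p\in\cZ(z,d)$ a diagram $\pi(p)$ on a multiset
$\Sigma(p)$. It is read off from the solutions of the explicit differential
operator (\ref{D}) by linear algebra.

\noindent{\bf Theorem 2.} {\em Let $z\in\C^N$ be admissible and $p\in\cZ(z,\xi)$.

{\rm(a)} If $\xi\notin\Z$, then $p$ lies in $\Spec V_\la$ for exactly one $\la$. It
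is determined by $\det(s-\Theta)=\chi_\la(s)$.

{\rm(b)} If $\xi=d\in\Z_{\ge0}$, then $p\in\Spec V_\la$ if and only if
$\Sigma_\la=\Sigma(p)$ and, for every interval $I$,
\begin{equation}\label{ineq}
\#\{\hbox{arcs of $\pi(p)$ with both ends in $I$}\}\ \leq\
\min\big(|I\cap(A_\la\setminus B_\la)|,\ |I\cap(B_\la\setminus A_\la)|\big).
\end{equation}}

\noindent{\bf Theorem 3.} {\em Let $z$ be real and admissible, and let $\xi$ be
real. Then all points of $\cZ$ are real, and the joint spectrum of the $\bH_i$ in
every $V_\la$ is simple.

{\rm(a)} If $\xi\notin\Z$, every $E_p$ is irreducible and
$|\cZ|=\sum_\la\dim V_\la$.

{\rm(b)} If $\xi=d\in\Z_{\ge0}$, then every $\pi(p)$ is a cup diagram and
$E_p\cong P_{\pi(p)}$. Each cup diagram $\pi$ occurs at $N_\pi\geq1$ points. The
numbers $N_\pi$ do not depend on $z$ and are determined by
$\C[W]\cong\bigoplus_\pi P_\pi^{\oplus N_\pi}$. The total number of points is
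\begin{equation}\label{count}
|\cZ|=\sum_\la2^{-k(\la)}\dim V_\la .
\end{equation}}

Combining these theorems with (\ref{sw}), we obtain the answer for magnets.

\noindent{\bf Corollary 1.} {\em A point $p\in\cZ$ is an eigenvalue of the magnet
with $V_\pm=\C^{r_\pm|s_\pm}$ if and only if one of the $\la$ described in
Theorem 2 satisfies $\la^\pm_{r_\pm+1}\le s_\pm$. For real parameters its degeneracy
is the sum of $\dim\mathbb S_{\la^+}(V_+)\dim\mathbb S_{\la^-}(V_-)$ over these
$\la$. If $r_\pm\geq N$, the spectrum of the magnet is all of $\cZ$.}

\noindent{\bf Corollary 2.} {\em The Calogero-Moser cellular characters of $W$ are
the irreducible characters if $\xi\notin\Z$, and the characters of the $P_\pi$, with
$\pi$ a cup diagram, if $\xi=d$. They coincide with Lusztig's constructible
characters for positive weights with ratio $\xi$. The cellular characters of type
${\rm D}_N$ are also the constructible ones.}

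\paragraph{Example.}
Let $N=2$ and $\xi=1$. The pairs $((1,1),\emptyset)$, $((1),(1))$ and
$(\emptyset,(2))$ share the multiset $\{0,0,1,2,3\}$. Their singles in $B_\la$ are
$1$, $2$ and $3$ respectively. The two cup diagrams have the arc $(1,2)$ or the arc
$(2,3)$. They describe the two coincidences between (\ref{ex1}) and (\ref{ex2}). At
$x_1=-x_2$ these two points merge at $p=0$, and the diagram has the arc $(1,3)$.
The spectrum in $V_{((1),(1))}$ is then not simple, so the reality assumption in
Theorem 3 cannot be dropped. For $N=3$, Theorem 3 gives $10$, $14$ and $16$ points
for $\xi=0$, $\pm1$ and $\pm2$, and $20$ points for all other real $\xi$.

\section{Proof of duality}

\paragraph{Proof of Theorem 1.}
We use a stationary form of the Matsuo-Cherednik projection \cite{Mat,Ch}. For
$\om\in\C^N$ put $\om_{-a}=-\om_a$ and define operators on $\C[W]$ by
$\Omega_aw=\om_{w^{-1}a}w$. They satisfy $\Omega_as_{ab}=s_{ab}\Omega_b$. For
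$i\neq k$ the commutator
\[
[\Omega_i,\bH_k]=\frac{(\Omega_i-\Omega_k)s_{ik}}{z_k-z_i}
+\frac{(\Omega_i+\Omega_k)s_{i,-k}}{z_i+z_k}
\]
is symmetric in $i$ and $k$. Hence the operators $\bH^\om_a=\Omega_a+\bH_a$ commute.

Let all differences $\om_a-\om_b$, $a\neq b$, be large. Then the $\bH_a^\om$ have
$|W|$ distinct joint eigenvalues $p$, and each eigenvector $\psi$ is close to an
element of $W$. Let $\langle\,\cdot\,\rangle$ denote the sum of the coefficients. It
is a $W$-invariant functional, and $\langle\psi\rangle\ne0$. The numbers
$u_a^{(j)}=\langle\Omega_a^j\psi\rangle$ satisfy
\[
p_au_a^{(j)}=\langle\Omega_a^j\bH_a^\om\psi\rangle
=u_a^{(j+1)}+\sum_{b\ne a}\frac{c_{ab}}{z_a-z_b}\,u_b^{(j)},
\]
that is, $u^{(j+1)}=L^Tu^{(j)}$. So $u^{(j)}=\langle\psi\rangle(L^T)^j\one$. Sum over
$a$ and use Lemma 1(i). Since $\sum_a\Omega_a^j$ is the scalar $\sum_a\om_a^j$, we
get
\begin{equation}\label{level}
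\tr L^j=\sum_a\om_a^j .
\end{equation}
Thus (\ref{level}) holds as an operator identity with $p=\bH^\om$ for an open set of
$\om$, and therefore for all $\om$. At $\om=0$ this is the first assertion.

The leading terms of $\tr L^{2j}$ in $p$ are $2\sum_ip_i^{2j}$. Hence the map
$p\mapsto(\tr L^{2j})_{j=1}^N$ is finite of degree $2^NN!=|W|$. For $\om$ as above,
the joint eigenvalues therefore exhaust the solutions of (\ref{level}). So
$\det(s-\sum t_i\bH_i^\om)$ is the product of $s-\sum t_ip_i$ over these solutions,
counted with multiplicities. Both expressions are holomorphic in $\om$, and their
equality at $\om=0$ is the second assertion. \qed

\paragraph{The Fuchsian operator.}
Fix an integer $d\ge0$ and write $\xi=d+\eps$, where $\eps\notin\Z$ or $\eps=0$. Put
$n=m+N$, $h=x\,\partial_x$ and
\[
\Pi_0(s)=\prod_{j=0}^{m-1}(s-\eps-j)\prod_{j=0}^{N-1}(s-j),\qquad
\Pi_\la(s)=\prod_{j\in A_\la}(s-\eps-j)\prod_{j\in B_\la}(s-j).
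\]
Let $\kappa$ be the sum of the roots of $\Pi_0$. For $p\in\C^N$ define
\begin{equation}\label{r}
T=\Theta+\xi/2+N-1,\qquad r(s)=-\Pi_0(s)\,(s-T)^{-1}\one .
\end{equation}
The components $r_i(s)$ are polynomials if and only if $\Pi_0(T)\one=0$. In that
case $r_i(s)=-s^{n-1}+\dots$, and we put
\begin{equation}\label{D}
D=\Pi_0(h)+\sum_{i=1}^N\frac{x}{x-x_i}\,r_i(h).
\end{equation}
For a given $z$, the coefficient of $s^{n-1}$ in $(s-T)r=-\Pi_0\one$ recovers
$T_{ii}$, and hence $p$, as a holomorphic function of the coefficients of $D$. We
use the Wronskian $\Wr=\det(h^lf_j)_{0\le l<n}$. By Liouville's formula, the
Wronskian of a basis of $\ker D$ is proportional to $x^\kappa\prod_i(x-x_i)$.

\paragraph{Non-integer boundary parameter.}
Let $\eps\notin\Z$. Denote by $\Omega_\la(\eps)$ the set of spaces
$U=x^\eps U_+\oplus U_-$, where $U_+$ and $U_-$ are spaces of polynomials whose sets
of degrees are $A_\la$ and $B_\la$. It is a product of two Schubert cells, isomorphic
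to $\C^N$.

Take a basis $f_j$ of $U$ and expand it in powers of $x$. A determinant formed from
two equal powers vanishes. Therefore
\begin{equation}\label{minors}
\hbox{every $n\times n$ minor of $(h^lf_j)_{0\le l\le n}$ is $x^\kappa$ times a
polynomial of degree $\le N$.}
\end{equation}
The order of the Wronskian at $0$ is the sum of the orders occurring in $U$, and
the same holds for degrees. So $\Wr={\rm const}\cdot x^\kappa w_U(x)$, where $w_U$ is
monic of degree $N$.

The \emph{Wronski map} $U\mapsto w_U$ is homogeneous with respect to rescaling of
$x$. The weights of the coordinates on $\Omega_\la(\eps)$ are the hook lengths of
$\la^\pm$, and the weights on the target are $1,\dots,N$. If $w_U=x^N$, then the sum
of the orders equals the sum of the degrees, so $U$ is spanned by monomials and is
the origin of the cell. Hence the Wronski map is finite, and its degree is
\begin{equation}\label{degree}
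N!\Big/\prod(\hbox{hook lengths})=\dim V_\la .
\end{equation}

\noindent{\bf Lemma 2.} {\em Let $U\in\Omega_\la(\eps)$ and $w_U=\prod_i(x-x_i)$,
with $z$ admissible. Then there is a unique $p=p(U)$ such that $U$ is the kernel of
(\ref{D}). Moreover, $p\in\cZ$ and $\det(s-\Theta)=\chi_\la(s)$.}

\noindent{\it Proof.} Let $D$ be the operator of order $n$, monic in $h$, with
kernel $U$. By (\ref{minors}) its coefficients are regular at $0$ and $\infty$ and
have at most simple poles at the $x_i$. Since $w_U(0)\ne0$, the orders at $0$ in
$U_+$ and $U_-$ are $0,\dots,m-1$ and $0,\dots,N-1$. So $D$ has the form (\ref{D})
with some polynomials $r_i=-s^{n-1}+\dots$. Its value at $x=\infty$ gives
$\Pi_\la=\Pi_0+\sum_ir_i$.

The orders of the functions in $U$ at $x_i$ are $0,\dots,n-2,n$. So the polynomials
$q$ of degree at most $n$ with $(q(h)f)(x_i)=0$ for all $f\in U$ form a line.
Evaluate $(1-x_i/x)Df=0$ and its $h$-derivative at $x_i$. We find that this line
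contains both
\[
r_i(s)\qquad\hbox{and}\qquad
s\,r_i(s)+\Pi_0(s)+\sum_{k\ne i}\frac{x_i}{x_i-x_k}\,r_k(s).
\]
Define $T_{ii}$, and hence $p_i$, as the ratio of the second polynomial to the
first. Then $(s-T)r=-\Pi_0\one$, which is (\ref{r}). By (\ref{conj}),
\[
\frac{\Pi_\la(s)}{\Pi_0(s)}=1-\one^T(s-T)^{-1}\one
=\frac{\det(s-T-J)}{\det(s-T)}=\frac{\det(s-1-T)}{\det(s-T)} .
\]
The left side telescopes into the product of $(s-1-\tau)/(s-\tau)$ over the boxes of
$\la$, where $\tau$ is the shifted content plus $\xi/2+N-1$. A monic polynomial $q$
is determined by $q(s-1)/q(s)$. Hence $\det(s-\Theta)=\chi_\la(s)$.

It remains to show that $p\in\cZ$. The roots of $\Pi_0$ form two strings, which end
at $c_+=\eps+m-1$ and $c_-=N-1$. We have $Y=X^{-1}(T-c_+)(T-c_-)$. Let $c$ be a root
and let $c+l$ be the end of its string. Some $f\in U$ has the expansion
$x^c+O(x^{c+l+1})$, so $Dx^c=O(x^{c+l+1})$. On the other hand,
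\[
Dx^c=-\sum_{j\geq1}x^{c+j}\,\one^Tv_j,\qquad v_j=X^{-j}r(c).
\]
So $\one^Tv_j=0$ for $1\le j\le l$. Now $Tv_0=cv_0$, and (\ref{conj}) gives
$TX^{-1}=X^{-1}(T+1)-JX^{-1}$. By induction, $Tv_j=(c+j)v_j$ for $j\le l$. Hence
$Yv_j$ is a multiple of $v_{j+1}$ for $j<l$, and $Yv_l=0$. Thus $Y^mr(c)=0$ for every
root $c$. Lagrange interpolation gives $\one=-\sum_cr(c)/\Pi_0'(c)$, and Lemma 1(ii)
applies. \qed

\noindent{\bf Lemma 3.} {\em For $\eps\notin\Z$ and admissible $z$, the map
$U\mapsto p(U)$ is a bijection from the fibre of the Wronski map over
$\prod_i(x-x_i)$ onto $\Spec V_\la$. The multiplicity $\mu_\la(p(U))$ is the local
degree of the Wronski map at $U$.}

\noindent{\it Proof.} The map is injective, because $p$ determines $D$. By Lemma 2
and Theorem 1, $p(U)\in\Spec V_{\la'}$ for some $\la'$. In the asymptotic zone
$\Theta$ tends to a triangular matrix. By (\ref{jm}), its characteristic polynomial
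at any point of $\Spec V_{\la'}$ tends to $\chi_{\la'}$. The polynomials
$\chi_{\la'}$ are pairwise distinct for $\xi\notin\Z$. So $\la'=\la$ if the ratios
$z_i/z_{i+1}$ are small enough.

For generic $z$ in this zone the fibre has $\dim V_\la$ points by (\ref{degree}).
Hence the determinant (\ref{char}) equals $\prod_U(s-\sum t_ip_i(U))$, where $U$
runs over the fibre with multiplicities. Both sides are holomorphic on the connected
set of admissible $z$, so they agree everywhere. \qed

Theorem 2(a) follows from Theorem 1 and Lemmas 2 and 3.

\paragraph{Integer boundary parameter.}
Let $\cP$ be the space of polynomials of degree at most $2N+d$, and let
$\cA=\cP\oplus\cP$. We identify $(g,f)\in\cA$ with the function
\[
g\,\ell_\eps+f,\qquad \ell_\eps=\frac{x^\eps-1}{\eps},\qquad \ell_0=\log x .
\]
The space $\cA$ is filtered by the degree $\max(\deg g,\deg f)$. We write $\gr_jU$
for the graded pieces of a subspace $U$, and call a linear map \emph{filtered} if it
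does not raise the degree. The operator
\[
\nu_\eps(g,f)=(0,\,g-\eps f)
\]
is filtered and satisfies $\nu_\eps^2=-\eps\nu_\eps$. For $\eps\neq0$ it equals $0$
on $x^\eps\cP$ and $-\eps$ on $\cP$. Therefore $\Omega_\la(\eps)$ consists of the
$\nu_\eps$-stable subspaces $U$ such that $\nu_\eps$ has on $\gr_jU$ one eigenvalue
$0$ if $j\in A_\la$, one eigenvalue $-\eps$ if $j\in B_\la$, and no others. The
operator $\nu=\nu_0$ is, up to a constant, the logarithm of the monodromy around
$x=0$.

\noindent{\bf Lemma 4.} {\em Let $p\in\Spec V_\la$, with $\eps\notin\Z$ or
$\eps=0$. Then (\ref{D}) is defined, and $U(p)=\ker D$ is a $\nu_\eps$-stable
subspace of $\cA$. The rank of $\nu_\eps$ on $U(p)$ is $N$, and $\dim\gr_jU(p)$ is
the multiplicity of $j$ in $\Sigma_\la$. The space $U(p)$ depends continuously on
$(z,\eps,p)$, and analytically along analytic curves.}

\noindent{\it Proof.} For $\eps\notin\Z$ the first assertions follow from Lemma 3.
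At $\eps=0$ the point $p$ is a limit of points of $\Spec V_\la$ with $\eps\neq0$. The
equalities $\Pi_0(T)\one=0$ and $\Pi_\la=\Pi_0+\sum r_i$ pass to the limit.

We have $h(g,f)=(hg+\eps g,\,g+hf)$. So the restriction of $\prod_i(x-x_i)D$ to $\cA$
is given by a matrix that is polynomial in $(z,\eps,p)$. Its kernel has dimension at
least $n$ by semicontinuity, and at most $n$ because $D$ has order $n$. The dimension
is thus constant, which gives continuity and analyticity. It follows that $U(p)$ is
$\nu$-stable at $\eps=0$, and that $\nu$ has rank at most $N$ on it.

The terms of highest degree of the solutions are annihilated by $\Pi_\la(h)$, and the
terms of lowest order at $0$ by $\Pi_0(h)$. By dimension, these terms span the two
kernels. The first fact gives $\dim\gr_jU(p)$. The numbers $j=0,\dots,N-1$ are double
roots of $\Pi_0$, so the second fact gives solutions beginning with $x^j\log x$.
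Hence the rank is at least $N$. \qed

Now let $\eps=0$, $p\in\cZ$ and $U=U(p)$. By Theorem 1, Lemma 4 applies with some
$\la$. Let $\Sigma(p)=\Sigma_\la$; this is the multiset of degrees in $U$. The space
$\nu U$ has two filtrations, by degree and by the images $\nu(U_{\le j})$. Choose a
basis $g_\al$ compatible with both, and for each $\al$ a preimage $f_\al\in U$ of
least degree. Complete the $g_\al$ by vectors $g_c$ to a basis of $U\cap\ker\nu$
compatible with the degree. We get a basis of $U$, compatible with the degree, such
that
\begin{equation}\label{basis}
\nu f_\al=g_\al,\qquad \nu g_\al=0,\qquad \nu g_c=0 .
\end{equation}
It consists of $N$ pairs $g_\al,f_\al$ and $d$ vectors $g_c$.

If $j$ is a double, then $\gr_jU=\gr_j\cA$, and $\nu$ has rank one on this space. So
the two basis vectors of degree $j$ form a pair, which we call a \emph{trivial arc}
$(j,j)$. The remaining $k$ pairs define arcs $(\deg g_\al,\deg f_\al)$, and the
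degrees of the $g_c$ define rays. This is the \underline{diagram $\pi(p)$}. It does
not depend on the choices made. Indeed, the number of arcs in an interval $[i,j]$,
including the trivial ones, is the rank of $\nu$ on $U_{\le j}/U_{<i}$.

\paragraph{Proof of Theorem 2(b).}
We first show that $p\in\Spec V_\la$ if and only if
\begin{equation}\label{limit}
U(p)=\lim U_l,\qquad U_l\in\Omega_\la(\eps_l),\qquad 0\ne\eps_l\to0 .
\end{equation}
The ``only if'' part is contained in Lemma 4. Assume (\ref{limit}) and choose
convergent bases. The minors (\ref{minors}) converge, and the limit of the Wronskians
is a nonzero multiple of $x^\kappa\prod(x-x_i)$. So $w_{U_l}=\prod(x-(z_i^{(l)})^2)$
with $z^{(l)}\to z$, and the operators with kernels $U_l$ converge to $D$. Hence
$p(U_l)\to p$. By Lemma 3 and continuity of the spectrum, $p\in\Spec V_\la$.

Suppose that $p\in\Spec V_\la$. Then $\Sigma_\la=\Sigma(p)$, so the filtrations of the
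$U_l$ in (\ref{limit}) converge to that of $U=U(p)$. On the subquotient of $U_l$
corresponding to an interval $I$, the operators $\nu_{\eps_l}$ and
$\nu_{\eps_l}+\eps_l$ have ranks $|B_\la\cap I|$ and $|A_\la\cap I|$. Both operators
tend to $\nu$, and the rank cannot increase in the limit. Subtracting the number of
doubles in $I$ gives (\ref{ineq}).

Conversely, assume $\Sigma_\la=\Sigma(p)$ and (\ref{ineq}). The closed intervals
spanned by any set of arcs cover a disjoint union of intervals. By (\ref{ineq}), this
union contains at least as many singles of $A_\la$ as there are arcs in the set. By
Hall's marriage theorem we can assign distinct singles of $A_\la$ to the arcs, each
lying in the interval spanned by its arc. We do the same for $B_\la$, and join the two
singles assigned to each arc. The resulting diagram $\pi'$ is oriented by $\la$.
Every interval contains at least as many arcs of $\pi'$ as of $\pi(p)$.

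Order the basis (\ref{basis}) by degree, with $g_\al$ before $f_\al$ for trivial
arcs. Then $\nu|_U$ is the strictly upper triangular matrix with one entry $1$ for
each arc, trivial or not. Let $\nu'$ be the analogous matrix for $\pi'$. We use
Melnikov's theorem \cite[Theorem 3.5]{Mel}: \emph{the matrix of one partial matching
lies in the closure of the orbit of the matrix of another, under conjugation by upper
triangular matrices, if and only if no interval contains more pairs of the first than
of the second}. It gives $\nu|_U=\lim b_l\nu'b_l^{-1}$ with upper triangular $b_l$.

Let $\Delta$ be the diagonal matrix with $0$ at the positions of $A_\la$ and $-1$ at
those of $B_\la$; a double has one position of each kind. For $\eps_l\neq0$ tending to
zero fast enough,
\[
u_l=b_l(\nu'+\eps_l\Delta)b_l^{-1}\to\nu|_U,\qquad u_l^2=-\eps_lu_l .
\]
The last equality holds because $\la$ orients $\pi'$. Put $\rho(g,f)=f$ and define
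\[
\varphi_l:U\to\cA,\qquad
\varphi_l(v)=\big(\rho((u_l+\eps_l)v),\ \rho(v)\big).
\]
This map is filtered, tends to the inclusion, and satisfies
$\nu_{\eps_l}\varphi_l=\varphi_lu_l$. For large $l$ it is injective on every
$\gr_jU$. So $\varphi_l(U)\in\Omega_\la(\eps_l)$, and (\ref{limit}) holds. \qed

\paragraph{Two lemmas on cup diagrams.}
Let $U=U(p)$ at $\eps=0$. Fix a filtered projection $\pr:\cA\to U$. Let $\cT$ be the
space of filtered maps $\delta:U\to\ker\pr$ such that $\eta=\nu\delta-\delta\nu$
takes values in $U$, strictly lowers the degree, and maps $U\cap\ker\nu$ into
$\nu U$. The following lemmas are proved in the appendix.

\noindent{\bf Lemma 5.} {\em If $\pi(p)$ is a cup diagram, then $\dim\cT\le N$.}

\noindent{\bf Lemma 6.} {\em The characters of the $P_\pi$, where $\pi$ runs over the
cup diagrams, are linearly independent. For each such $\pi$, some joint eigenspace of
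the elements (\ref{jm}) in $\C[W]$, with $\xi=d$, is a positive multiple of
$P_\pi$.}

\paragraph{Proof of Theorem 3.}
The points of $\cZ$ are real, because by Theorem 1 they are eigenvalues of Hermitian
operators.

\noindent\underline{Step 1: $\xi\notin\Z$.} Let $p\in\Spec V_\la$. Move $z$ along any
real line. There is an analytic branch of eigenvalues through $p$, and by Lemma 4 it
gives an analytic curve in $\Omega_\la(\eps)$ with Wronskians $\prod(x-z_i(t)^2)$. So
the differential of the Wronski map at $U(p)$ is surjective, and the local degree is
$1$. By Lemma 3, $\mu_\la(p)=1$. Together with Theorem 2(a) this proves part (a).

From now on $\xi=d$, $p\in\Spec V_\la$ and $U=U(p)$. Consider an analytic curve
$(z(t),\eps(t),p(t))$ which starts at $(z,0,p)$ and has $p(t)\in\Spec V_\la$. For small
$t$ the map $\pr:U(p(t))\to U$ is a filtered isomorphism. Its inverse $\varphi_t$ is
analytic in $t$. It is also filtered, since by Lemma 4 the two filtrations have the
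same dimensions. Put $u_t=\pr\circ\,\nu_{\eps(t)}\circ\varphi_t$. Then
\begin{equation}\label{ut}
\nu_{\eps(t)}\varphi_t=\varphi_tu_t,\qquad u_t^2=-\eps(t)u_t,\qquad
{\rm rank}\,u_t=N .
\end{equation}
The action of $u_t$ on $\gr_jU$ depends only on $\la$ and $\eps(t)$. It is $0$ for a
single in $A_\la$ and $-\eps(t)$ for a single in $B_\la$. For a double it is the action
of $\nu_{\eps(t)}$ on $\gr_j\cA$, because $\pr$ induces the identity on that space.

\noindent\underline{Step 2: $\la$ orients $\pi(p)$.} Take an analytic branch with $z$
fixed and $\eps(t)=t$, and write $u_t=\nu+t\dot u+\dots$. By (\ref{ut}),
$\nu\dot u+\dot u\nu=-\nu$. Let $\al$ be a nontrivial arc. Apply this identity to
$f_\al$ and take the coefficient of $g_\al$. We find that the diagonal entries of
$\dot u$ at $f_\al$ and at $g_\al$ add up to $-1$. Such an entry is $0$ at a single of
$A_\la$ and $-1$ at a single of $B_\la$. So the arc has one end in each set.

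Conversely, every orientation of $\pi(p)$ satisfies (\ref{ineq}). Thus
$p\in\Spec V_\la$ if and only if $\la$ orients $\pi(p)$.

\noindent\underline{Step 3: $\pi(p)$ is a cup diagram.} Suppose that a ray $c$ lies
under an arc $(i,j)$. Change $\la$ to $\la'$ by putting $i,j$ into $A_{\la'}$ and $c$
into $B_{\la'}$. Suppose instead that two arcs $(i,j)$, $(i',j')$ satisfy
$i<i'<j<j'$. Then put $i,j$ into $A_{\la'}$ and $i',j'$ into $B_{\la'}$.

In both cases each arc of $\pi(p)$ spans its own pair of singles, one in $A_{\la'}$ and
one in $B_{\la'}$. For the affected arcs these pairs are $(c,j)$ in the first case, and
$(i,i')$, $(j,j')$ in the second. So (\ref{ineq}) holds for $\la'$, and
$p\in\Spec V_{\la'}$ by Theorem 2(b). But $\la'$ does not orient $\pi(p)$, which
contradicts Step 2.

\noindent\underline{Step 4: $\mu_\la(p)=1$.} Take two curves as above with the same
$\eps(t)$, and suppose that $\varphi'_t-\varphi_t=t^q\delta+\dots$ with $\delta\ne0$.
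We claim that $\delta\in\cT$.

Clearly $\delta$ is filtered and $\pr\circ\,\delta=0$. We have
$u'_t-u_t=t^q\eta+\dots$ for some $\eta\in{\rm End}\,U$, and (\ref{ut}) gives
$\eta=\nu\delta-\delta\nu$. The operators $u_t$ and $u'_t$ agree on the graded pieces,
so $\eta$ strictly lowers the degree. Since the rank of $u_t$ is constant, any
$v\in U\cap\ker\nu$ extends to an analytic family $v_t\in\ker u_t$. Then
$u'_tv_t=t^q\eta v+\dots$ lies in the image of $u'_t$. This image tends to $\nu U$, so
$\eta v\in\nu U$. The claim follows.

Let $x$ range over a small disc which avoids $0$ and the $x_i$. For a linear map
$\varphi:U\to\cA$ close to the inclusion and for small $\eps$, put
$F(\varphi,\eps)=h\Wr/\Wr$, where $\Wr$ is the Wronskian of $\varphi(U)$. This is
holomorphic in $(\varphi,\eps)$. Along our curves
\[
F(\varphi_t,\eps(t))=\kappa+\sum_i\frac{x}{x-z_i(t)^2},
\]
where $\kappa$ depends only on $\eps(t)$. Let $F'$ be the derivative of $F$ in
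$\varphi$ at the inclusion and $\eps=0$.

Compare the constant curve with an analytic branch along which $\eps=0$ and only $z_i$
moves, with unit speed. This gives $\delta_i\in\cT$ with
$F'(\delta_i)=2z_ix/(x-x_i)^2$. These $N$ functions are linearly independent. By Step 3
and Lemma 5, $F'$ is injective on $\cT$.

Now suppose that $\mu_\la(p)\geq2$. With $z$ fixed and $\eps(t)=t$, two analytic
branches of eigenvalues in $V_\la$ pass through $p$. By Step 1 they are different for
small $t\ne0$. Since $U(p(t))$ determines $p(t)$, they give a nonzero $\delta\in\cT$.
The two branches have the same $F$, so $F'(\delta)=0$. This is a contradiction.

\noindent\underline{Step 5: counting.} Steps 2--4 show that $E_p\cong P_{\pi(p)}$.
Hence $\C[W]\cong\bigoplus_pP_{\pi(p)}$. By the first part of Lemma 6 this determines
the numbers $N_\pi$, independently of $z$. For real $z$ in the asymptotic zone, each
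joint eigenspace of (\ref{jm}) is isomorphic to the sum of the $E_p$ with
$(z_ip_i/2)$ close to its eigenvalue. So Lemma 6 also gives $N_\pi\geq1$. Finally,
each $p$ occurs in exactly $2^k$ representations, all of which have $k(\la)=k$. Thus
$\sum_\la2^{-k(\la)}\mu_\la(p)=1$, and summation over $p$ gives (\ref{count}). \qed

\paragraph{Proof of Corollary 2.}
The cellular characters are defined in \cite{BR} (see also \cite{Lac}) through the
multiplicities of the eigenvalues of the $\bH_i$ over the field $\C(z)$. They are
therefore the characters of the $E_p$ for $z$ in a nonempty Zariski open set. For
$\xi\notin\Z$ the $E_p$ are then irreducible, by Lemma 3 and Theorem 2(a). For $\xi=d$
we choose a real point of this set and apply Theorem 3.

In Lusztig's list \cite[Ch.~22]{Lus} the constructible representations of type B are
the irreducible ones if the ratio of the weights is not an integer. If the ratio is
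$d$, they are the representations (\ref{P}). His symbols are the pairs
(\ref{symbol}), and his admissible involutions are the cup diagrams.

For $\xi=0$ the $\bH_i$ lie in the group algebra of the subgroup of type ${\rm D}_N$,
and $E_p$ is induced from the corresponding eigenspace of this subgroup. If $k\ge1$,
that eigenspace must be the sum of the restrictions of the $V_\la$ over the
orientations of $\pi(p)$, taken up to the exchange of $\la^+$ and $\la^-$. If $k=0$,
then $\la^+=\la^-$, and it is one of the two halves of $V_\la$. Both halves occur,
since both occur in the regular representation. This is Lusztig's list for type D.
\qed

\section{Conclusion}

The zero level of the rational Calogero-Moser models of types B, C and D is exactly the
union of the spectra of the Gaudin magnets with boundary. For non-integer $\xi$ the
spectrum of the matrix $\Theta$ tells to which magnets a point belongs. For integer
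$\xi$ this is decided by the diagram $\pi(p)$. For real parameters we also know every
degeneracy and the number of points.

Two limitations should be noted. For non-real special $z$ and integer $\xi$ we
determine when $\mu_\la(p)$ is nonzero, but we give no formula for its value. Also,
Corollary 2 concerns characters only. The stronger conjecture of \cite{BR}, that the
Calogero-Moser and Kazhdan-Lusztig cells coincide as subsets of $W$, is not proved here.

It is natural to ask whether the trigonometric and relativistic models, in particular
those of \cite{KSS}, admit a similar description at resonant values of the boundary
parameters.

\section*{Appendix: proof of the lemmas on cup diagrams}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\paragraph{Proof of Lemma 5.}
In this proof the arcs include the trivial ones. The basis (\ref{basis}) splits $U$
into $N$ arc summands and $d$ ray summands. Let $\delta\in\cT$. Since $\nu^2=0$, the
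operator $\eta=\nu\delta-\delta\nu$ anticommutes with $\nu$. We first find a filtered
$\theta\in{\rm End}\,U$ with $\eta=\nu\theta-\theta\nu$. It suffices to treat each block
of $\eta$ separately. Below $\al=(i,j)$ and $\be=(i',j')$ are arcs, $c$ is a ray, and
$\theta$ vanishes on the basis vectors not mentioned.

\begin{itemize}
\item \emph{Ray to ray.} The block is zero, since $\eta$ maps $U\cap\ker\nu$ into
$\nu U$.

\item \emph{Ray $c$ to arc $\al$.} The block is $g_c\mapsto ag_\al$. If $a\neq0$, then
$i<c$. The ray is not under the arc, so $j<c$. Take $\theta g_c=af_\al$.

\item \emph{Arc $\al$ to ray $c$.} The block is $f_\al\mapsto ag_c$, $g_\al\mapsto0$.
If $a\ne0$, then $c<j$, and so $c<i$. Take $\theta g_\al=-ag_c$.

\item \emph{Arc $\al$ to arc $\be$.} The block is $f_\al\mapsto af_\be+bg_\be$,
$g_\al\mapsto-ag_\be$. We treat the two terms separately. If $a\ne0$, then $j'<j$ and
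$i'<i$. The arcs do not cross, so $j'<i$, and we take $\theta g_\al=-af_\be$. If
$b\neq0$, then $i'<j$. When $j'\le j$, take $\theta f_\al=bf_\be$. When $j'>j$, the
absence of crossings gives $i'<i$, and we take $\theta g_\al=-bg_\be$.
\end{itemize}

Let $\mathcal H$ be the space of filtered maps $U\to\cA$ that commute with $\nu$, and
let $\mathcal E\subset\mathcal H$ consist of those with values in $U$. Then
$\delta-\theta\in\mathcal H$, and its class modulo $\mathcal E$ depends linearly on
$\delta$. If this class is zero, then $\delta$ takes values in $U\cap\ker\pr=0$. Hence
$\dim\cT\le\dim\mathcal H-\dim\mathcal E$.

An element of $\mathcal H$ sends $g_c$ to a polynomial of degree at most $c$. It sends
$f_\al$ to $g\log x+f$ with $\deg g\le i$ and $\deg f\le j$, and it sends $g_\al$ to
$g$. Therefore, by (\ref{symbol}),
\begin{equation}\label{dimH}
\dim\mathcal H=\sum_{e\in\Sigma(p)}(e+1)=N+\frac{m(m+1)}2+\frac{N(N+1)}2 .
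\end{equation}

The following elements of $\mathcal E$ are linearly independent.
\begin{itemize}
\item The maps $g_c\mapsto g_{c'}$ for rays $c'\le c$. There are $d(d+1)/2$ of them.
\item One map for each ray $c$ and arc $\al$: $g_c\mapsto g_\al$ if $c>j$, and
$f_\al\mapsto g_c$ if $c<i$.
\item Two maps for each arc: the identity and $\nu$ on its summand.
\item Two maps for each pair of distinct arcs. If $\be$ lies to the left of $\al$, they
are $(f_\al,g_\al)\mapsto(f_\be,g_\be)$ and $f_\al\mapsto g_\be$. If the arcs are
nested, they are $f_\al\mapsto g_\be$ and $f_\be\mapsto g_\al$.
\end{itemize}
Since $m=N+d$, we obtain
\[
\dim\mathcal E\ \geq\ \frac{d(d+1)}2+dN+2N+N(N-1)=\frac{m(m+1)}2+\frac{N(N+1)}2 .
\]
Together with (\ref{dimH}) this gives $\dim\cT\le N$. \qed

\paragraph{Proof of Lemma 6.}
The combinatorics here is that of Leclerc and Miyachi \cite{LM}. Among the orientations
of $\pi$ exactly one has the smallest $|\la^-|$, namely the one with the left ends of
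all arcs in $B_\la$. A cup diagram is determined by its multiset and the left ends of
its arcs. So the characters of the $P_\pi$ are triangular with respect to the
irreducible characters, and hence independent.

Consider pairs $(A,B)$ of sets of non-negative integers with $|A|=m$ and $|B|=N$.
Through (\ref{symbol}) they label pairs of partitions of arbitrary size. We regard
$P_\pi$ as the formal sum of the orientations of $\pi$. Let $F_i$ send $(A,B)$ to the
sum of the pairs obtained by replacing $i$ with $i+1$ in one of the two sets, whenever
this is possible. In terms of partitions, $F_i$ adds a box of shifted content
$i-N+1-d/2$. So the coefficient of $\la$ in
\begin{equation}\label{mono}
F_{i_N}\cdots F_{i_1}(\emptyset,\emptyset),
\end{equation}
where $(\emptyset,\emptyset)$ is the pair of empty partitions, counts the standard
tableaux of shape $\la$ with a given sequence of shifted contents. Thus (\ref{mono}) is
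the character of a joint eigenspace of (\ref{jm}) in $\C[W]$.

We show by induction on the sum of the elements of $\Sigma$ that a positive multiple of
$P_\pi$ is such a monomial. Let $e_i$ be the multiplicity of $i$ in $\Sigma$. If
$e_i<e_{i+1}$ for some $i$, exchange the positions $i$ and $i+1$ to get a smaller cup
diagram $\pi'$. If $(e_i,e_{i+1})$ is $(0,1)$ or $(1,2)$, then $F_iP_{\pi'}=P_\pi$. If
it is $(0,2)$, then $F_i^2P_{\pi'}=2P_\pi$.

Otherwise the $e_i$ are non-increasing, and the singles are consecutive integers. If
there is an arc, then an innermost arc has the form $(i,i+1)$. Replacing it by a double
at $i$ gives a smaller cup diagram $\pi'$ with $F_iP_{\pi'}=P_\pi$. If there are no
arcs, then $P_\pi=(\emptyset,\emptyset)$. \qed

\begin{small}
\begin{thebibliography}{99}

\bibitem{MTV12} E. Mukhin, V. Tarasov, A. Varchenko, \emph{KZ characteristic variety as
the zero set of classical Calogero-Moser Hamiltonians}, SIGMA 8 (2012) 072.

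\bibitem{GZZ} A. Gorsky, A. Zabrodin, A. Zotov, \emph{Spectrum of quantum transfer
matrices via classical many-body systems}, JHEP 01 (2014) 070; arXiv:1310.6958.

\bibitem{VZZ} M. Vasilyev, A. Zabrodin, A. Zotov, \emph{Quantum-classical duality for
Gaudin magnets with boundary}, arXiv:1911.11792.

\bibitem{VZZ2} M. Vasilyev, A. Zabrodin, A. Zotov, \emph{Quantum-classical
correspondence for ${\rm gl}(1|1)$ supersymmetric Gaudin magnet with boundary},
arXiv:2006.06717.

\bibitem{KSS} P. Koroteev, M. Shim, R. Singh, \emph{$q$-Opers and quantum/classical
duality beyond type A}, arXiv:2609.04739.

\bibitem{EG} P. Etingof, V. Ginzburg, \emph{Symplectic reflection algebras,
Calogero-Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147
(2002) 243--348.

\bibitem{BR} C. Bonnaf\'e, R. Rouquier, \emph{Cherednik algebras and Calogero-Moser
cells}, arXiv:1708.09764.

\bibitem{Lus} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph
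Series 18, AMS, 2003.

\bibitem{Lac} A. Lacabanne, \emph{On a conjecture about cellular characters for the
complex reflection group $G(d,1,n)$}, Ann. Math. Blaise Pascal 27 (2020) 37--64.

\bibitem{JL} N. Jacon, A. Lacabanne, \emph{On Calogero-Moser cellular characters for
imprimitive complex reflection groups}, Tunis. J. Math. 5 (2023) 605--625.

\bibitem{MTV09} E. Mukhin, V. Tarasov, A. Varchenko, \emph{Schubert calculus and
representations of the general linear group}, J. Amer. Math. Soc. 22 (2009) 909--940.

\bibitem{MTVre} E. Mukhin, V. Tarasov, A. Varchenko, \emph{On reality property of
Wronski maps}, arXiv:0710.5856.

\bibitem{Uv} F. Uvarov, \emph{Difference operators and duality for trigonometric Gaudin
and dynamical Hamiltonians}, arXiv:2202.06405.

\bibitem{KS} M. Kummer, E. Shamovich, \emph{Real fibered morphisms and Ulrich sheaves},
J. Algebraic Geom. 29 (2020) 167--198.

\bibitem{OP} M. Olshanetsky, A. Perelomov, \emph{Classical integrable
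finite-dimensional systems related to Lie algebras}, Phys. Rep. 71 (1981) 313--400.

\bibitem{Ch} I. Cherednik, \emph{A unification of Knizhnik-Zamolodchikov and Dunkl
operators via affine Hecke algebras}, Invent. Math. 106 (1991) 411--431.

\bibitem{BeRe} A. Berele, A. Regev, \emph{Hook Young diagrams with applications to
combinatorics and to representations of Lie superalgebras}, Adv. Math. 64 (1987)
118--175.

\bibitem{Ram} A. Ram, \emph{Seminormal representations of Weyl groups and Iwahori-Hecke
algebras}, Proc. London Math. Soc. 75 (1997) 99--133.

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.

\bibitem{Mat} A. Matsuo, \emph{Integrable connections related to zonal spherical
functions}, Invent. Math. 110 (1992) 95--121.

\bibitem{Mel} A. Melnikov, \emph{Description of B-orbit closures of order 2 in
upper-triangular matrices}, Transform. Groups 11 (2006) 217--247; arXiv:math/0312290.

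\bibitem{LM} B. Leclerc, H. Miyachi, \emph{Constructible characters and canonical
bases}, J. Algebra 277 (2004) 298--317.

\end{thebibliography}
\end{small}

\end{document}
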